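\documentclass[12pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\id{id}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Rey{Rey}
\DeclareMathOperator\Hig{Hig}

\newcommand{\gS}{\mathfrak S}
\newcommand{\T}{\mathfrak T}
\newcommand{\gU}{\mathfrak U}
\newcommand{\gB}{\mathfrak B}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\ot}{\otimes}
\newcommand{\ra}{\triangleleft}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Cor}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\numberwithin{equation}{section}

\begin{document}

\begin{center}{\bf \Large
A Hodge Decomposition for the Hochschild\\[1mm]
Cohomology of Factorizable Hopf Algebras}
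\vskip 9mm
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent The modular group is known to act projectively on the Hochschild
cohomology of a factorizable ribbon Hopf algebra. We use this action to
show that, in characteristic zero, the Hochschild cohomology ring has a
canonical second grading. The cup product respects this grading, the
Gerstenhaber bracket lowers it by one, and every block satisfies a hard
Lefschetz theorem with respect to the logarithm of the ribbon element. In
particular, the center of every block is a connected graded algebra.
\end{abstract}

\section*{Introduction}
In conformal field theory, the center of a factorizable ribbon Hopf
algebra~$A$ is the space assigned to the torus, and it accordingly carries a
projective action of the modular group (see \cite{Ke}, \cite{LM}, \cite{SZ}).
Lentner, Mierach, Schweigert and Sommerh\"auser extended this action
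in~\cite{LMSS} to all Hochschild cohomology groups, and it has since become
part of a derived field theory (see \cite{LMSS2}, \cite{N}, \cite{SW}). This
raises the question of what the action says about the ring on which it acts.
A model for an answer is provided by the small quantum groups. There, the
Hochschild cohomology of the principal block is the cohomology of polyvector
fields on the Springer resolution~\cite{BL}. It is therefore graded by the
degree of the polyvector fields, and Lachowska and Qi observed that the
symplectic form leads to an action of~$\sltwo$ (see \cite{LQ1}, \cite{LQ2}).
For a general Hopf algebra, no such variety is at our disposal.

In this article, we show that a structure of this kind nevertheless exists for
every factorizable ribbon Hopf algebra in characteristic zero. We construct a
canonical decomposition
\[HH^n(A,A) = \bigoplus_{j \ge 0} HH^n_{(j)}(A)\]
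according to a weight~$j$. The cup product adds weights, and the Gerstenhaber
bracket lowers their sum by one. The logarithm~$\ell$ of the unipotent part of
the ribbon element has weight two and takes the place of the Poisson bivector:
If~$B$ is a block of~$A$ and~$\ell^m$ is the highest power of~$\ell$ that is
nonzero on~$B$, then multiplication by~$\ell^{m-j}$ is an isomorphism from
$HH^n_{(j)}(B)$ to~$HH^n_{(2m-j)}(B)$ for $0 \le j \le m$. This holds block by
block, although the modular group does not preserve the blocks. The classes of
weight zero take the place of the functions, in that they are determined by
their values on the simple modules. The precise statement is
Theorem~\ref{Main}.

The closest analogue of our argument is Beauville's decomposition of the Chow
ring of an abelian variety (see \cite{B1}, \cite{B2}), where a Fourier
transform also exchanges two products. Polishchuk~\cite{P} used in that setting
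that one generator of~$\sltwo$ is a differential operator of order two. We
obtain the corresponding fact from the lantern relation, by refining the
determinant argument behind Vafa's theorem (see \cite{E}, \cite{V}). We borrow
the name Hodge decomposition from the theory for commutative
algebras~\cite{GS}.

Section~\ref{Sec:Traces} contains two facts about commutators in arbitrary
finite-dimensional algebras. In Section~\ref{Sec:Conv}, we introduce a
convolution product on Hochschild cohomology and check that the modular group
transforms it into the cup product. In Section~\ref{Sec:Log}, we prove that
multiplication by~$\ell$ has order two for the convolution product and complete
it to an $\sltwo$-triple. Section~\ref{Sec:Char} relates this triple to the
characters of~$A$. In Section~\ref{Sec:Hodge}, we prove the main theorem and
draw its consequences for the blocks.

Throughout, the base field~$K$ is algebraically closed of characteristic zero,
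and~$\ot$ means~$\ot_K$. For an invertible element~$b$ of a finite-dimensional
algebra, we write $b=b_sb_u$ for its Jordan decomposition. The element
$\log(b_u)$ is nilpotent, and its formation commutes with algebra
homomorphisms.

\section{Commutators and Hochschild Homology} \label{Sec:Traces}
Let~$A$ be a finite-dimensional algebra. Its dual space~$A^*$ is a bimodule via
$(a.\varphi.b)(x)=\varphi(bxa)$. The pairing
\[\langle f, a_0 \ot \dots \ot a_n \rangle := f(a_1 \ot \dots \ot a_n)(a_0)\]
identifies the Hochschild cochain complex with coefficients in~$A^*$ with the
dual of the Hochschild chain complex $C_n(A) := A^{\ot (n+1)}$. An algebra
homomorphism $\theta \colon A \to A'$ therefore induces a map
$\theta^* \colon HH^n(A',A'^*) \to HH^n(A,A^*)$, and inner automorphisms induce
the identity. The transpose of the Alexander-Whitney map is the cross product
\[\times \colon HH^p(A,A^*) \ot HH^q(A',A'^*) \to HH^{p+q}(A \ot A', (A \ot A')^*).\]
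It is associative and natural in both algebras, and the flip map takes
$x \times y$ to $(-1)^{|x||y|} y \times x$, where~$|x|$ denotes the degree
of~$x$. For these facts, we refer to~\cite[Sec.~4.1 and~4.2]{L}.

Suppose now that~$c \in A'$ commutes with~$\theta(A)$. Then
\[\theta_c(a_0 \ot a_1 \ot \dots \ot a_n) :=
c\,\theta(a_0) \ot \theta(a_1) \ot \dots \ot \theta(a_n)\]
is also a chain map, and it depends linearly on~$c$. We write~$\theta_c^*$ for
the map that it induces in cohomology.

\begin{Proposition} \label{Trace}
If $c,c' \in A'$ commute with~$\theta(A)$, then $\theta_{cc'}$
and~$\theta_{c'c}$ are homotopic.
\end{Proposition}
\begin{proof}
For $0 \le i \le n$, we define $h_i \colon C_n(A) \to C_{n+1}(A')$ by
\[h_i(a_0 \ot \dots \ot a_n) := c\,\theta(a_0) \ot \theta(a_1) \ot \dots \ot
\theta(a_i) \ot c' \ot \theta(a_{i+1}) \ot \dots \ot \theta(a_n).\]
Let~$\partial_k$ denote the face maps. We have
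$\partial_k h_i = h_{i-1} \partial_k$ for $k<i$ and
$\partial_k h_i = h_i \partial_{k-1}$ for $k>i+1$, where the case $k=n+1$ uses
that~$c$ commutes with~$\theta(a_n)$. Since~$c'$ commutes with~$\theta(a_i)$,
we have $\partial_i h_i = \partial_i h_{i-1}$ for $1 \le i \le n$. Finally,
$\partial_0 h_0 = \theta_{cc'}$ and $\partial_{n+1} h_n = \theta_{c'c}$. So
the~$h_i$ form a presimplicial homotopy, and $\sum_i (-1)^i h_i$ is a chain
homotopy by~\cite[Sec.~1.0]{L}.
\end{proof}

This is a relative version of the homotopy in~\cite[Prop.~1.3]{LMSS}. It shows
that~$\theta_c^*$ depends on~$c$ only modulo commutators in the centralizer
of~$\theta(A)$. The next proposition turns multiplicative relations into
congruences of this type.

\begin{Proposition} \label{Log}
For invertible elements $b,b'$ of a finite-dimensional algebra~$C$, we have
\[\log((bb')_u) \equiv \log(b_u) + \log(b'_u)\]
modulo the linear span~$[C,C]$ of the commutators.
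\end{Proposition}
\begin{proof}
Let~$t$ be a trace form on~$C$, i.e., a linear form that vanishes on~$[C,C]$.
We have to show that $b \mapsto t(\log(b_u))$ is a homomorphism. By
Wedderburn's principal theorem, $C = C_0 \oplus J$, where~$J$ is the radical
and~$C_0$ is a semisimple subalgebra. Let $\pi \colon C \to C_0$ be the
projection. The trace form $t \circ \pi$ vanishes on nilpotent elements,
because the restriction of~$t$ to~$C_0$ is a linear combination of matrix
traces. After replacing~$t$ by $t - t \circ \pi$, we may therefore assume that
$t(C_0)=0$.

Every invertible element of~$C$ has a unique expression $c\exp(x)$ with
$c \in C_0^\times$ and $x \in J$. We set $\psi(c \exp(x)) := t(x)$. In view of
\[c \exp(x)\, c' \exp(x') = cc' \exp(c'^{-1} x c') \exp(x'),\]
the Baker-Campbell-Hausdorff formula shows that~$\psi$ is a homomorphism of
algebraic groups from~$C^\times$ to the additive group of~$K$. Its differential
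at~$1$ is~$t$. Such homomorphisms preserve Jordan decompositions, so
$\psi(b_s)=0$. For $y := \log(b_u)$, the function $r \mapsto \psi(\exp(ry))$ is
an additive polynomial on~$K$ with derivative~$t(y)$ at zero, and so it is equal
to~$r\,t(y)$. This gives $\psi(b) = \psi(b_u) = t(\log(b_u))$.
\end{proof}

\section{The Convolution Product} \label{Sec:Conv}
From now on, $A$~is a factorizable ribbon Hopf algebra with
coproduct~$\Delta(a) = a_{(1)} \ot a_{(2)}$, counit~$\varepsilon$ and
antipode~$S$. We follow the conventions of~\cite{LMSS} and~\cite{SZ}. The
R-matrix $R = R_1 \ot R_2$ satisfies $\Delta^{\mathrm{cop}}(a)R = R\Delta(a)$
and
\[(\Delta \ot \id)(R) = R_{13}R_{23}, \qquad (\id \ot \Delta)(R) = R_{13}R_{12}.\]
Consequently $(S \ot \id)(R) = R^{-1}$ and $(S \ot S)(R) = R$. For the monodromy
matrix $Q = Q_1 \ot Q_2 := R_{21}R$, these axioms give
\begin{equation} \label{DeltaQ}
(\Delta \ot \id)(Q) = R_{32} Q_{13} R_{23} = Q_{23} \, R_{23}^{-1} Q_{13} R_{23}.
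\end{equation}
The ribbon element~$v$ is central and invertible, and satisfies
$\Delta(v) = Q(v \ot v)$. As~$A$ is ribbon, there is a grouplike element~$g$
with $S^2(a) = gag^{-1}$.

We recall what we need from~\cite{LMSS}. A bimodule~$M$ becomes a right
module~$M_{\ad}$ via $m \ra a := S(a_{(1)}).m.a_{(2)}$. We view right modules as
bimodules on which~$A$ acts from the left through~$\varepsilon$. By
\cite[Prop.~2.1]{LMSS}, the formula
\[\Omega(f)(a_1 \ot \dots \ot a_n) :=
a_{1(1)} \cdots a_{n(1)}.f(a_{1(2)} \ot \dots \ot a_{n(2)})\]
defines an isomorphism from the Hochschild cochain complex of~$M_{\ad}$ to that
of~$M$. It is natural in~$M$.

Let~$D$ be the space~$A^*$ with the bimodule structure
$(a.\varphi.b)(x) := \varphi(bxS^{-2}(a))$, and let $\rho \in A^*$ be a nonzero
right integral. The Radford map $\iota \colon A \to D$, given by
$\iota(a)(x) = \rho(ax)$, is a bimodule isomorphism by~\cite[Prop.~4.1]{LMSS}.
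The Drinfel'd map $\bar{\Phi}(\varphi) := \varphi(Q_1)Q_2$ is a bijection
from~$D$ to~$A$ that satisfies
\begin{equation} \label{PhiLin}
\bar{\Phi}(\varphi \ra a) = S^{-1}(a_{(2)}) \bar{\Phi}(\varphi) a_{(1)}.
\end{equation}
Hence $\sigma := S \circ \bar{\Phi} \circ \iota$ is an automorphism
of~$A_{\ad}$. We set
\[V^n := HH^n(A,A), \qquad V := \bigoplus_{n \ge 0} V^n,\]
so that $V^0=Z(A)$ is the center. The cup product, which we write as
juxtaposition, makes~$V$ a graded-commutative algebra. The generators of the
modular group act on~$V$ by $\gS := \Omega \circ \sigma_* \circ \Omega^{-1}$ and
$\T(x) := vx$. By \cite[Lem.~5.2 and Thm.~5.5]{LMSS}, we have
\begin{equation} \label{STS}
\gS \T \gS = \rho(v) \, \T^{-1} \gS \T^{-1}, \qquad \text{where } \rho(v) \neq 0.
\end{equation}

To define a second product on~$V$, we consider the tensor product $M \ot N$ of
two bimodules as a bimodule via~$\Delta$. For cochains~$f$ and~$f'$ of
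degrees~$p$ and~$q$ with values in~$M$ and~$N$, we set
\begin{align*}
&(f \odot f')(a_1 \ot \dots \ot a_p \ot b_1 \ot \dots \ot b_q) := \\
&\quad f(a_{1(1)} \ot \dots \ot a_{p(1)}).(b_{1(1)} \cdots b_{q(1)}) \ot
(a_{1(2)} \cdots a_{p(2)}).f'(b_{1(2)} \ot \dots \ot b_{q(2)}).
\end{align*}
This is the external product of~\cite[Chap.~XI]{CE}, restricted along~$\Delta$.
It satisfies the Leibniz rule
$d(f \odot f') = df \odot f' + (-1)^p f \odot df'$. Inserting the definitions
shows that the cup product is given by
\begin{equation} \label{Cup}
\Omega(x)\,\Omega(y) = \Omega(\mu_*(x \odot y))
\qquad \text{for } x,y \in HH^*(A,A_{\ad}),
\end{equation}
where $\mu \colon A_{\ad} \ot A_{\ad} \to A_{\ad}$ is the multiplication.

The map $D \to A^*$ that takes~$\varphi$ to $x \mapsto \varphi(xg)$ is a
bimodule isomorphism, and it preserves the product of the dual Hopf algebra
because~$g$ is grouplike. It follows that $\lambda(x) := \rho(xg)$ is a
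nondegenerate trace form. We identify the bimodules~$A$, $D$ and~$A^*$ by means
of this map and~$\iota$, so that $a \in A$ corresponds to the form
$x \mapsto \lambda(ax)$ in~$A^*$, and $Z(A)$ corresponds to the space of trace
forms. The product of the dual Hopf algebra then becomes a bimodule
homomorphism $\mu' \colon A \ot A \to A$.

\begin{Definition}
The convolution product of $x,y \in V$ is $x * y := \mu'_*(x \odot y)$.
\end{Definition}

Under the identification $V = HH^*(A,A^*)$, the formula for~$\odot$ turns into
the Alexander-Whitney formula, so that
\begin{equation} \label{ConvCross}
x * y = \Delta^*(x \times y).
\end{equation}
The unit for~$*$ is the element $\Lambda \in Z(A)$ that corresponds
to~$\varepsilon$. It is an integral, i.e., we have
$a\Lambda = \varepsilon(a)\Lambda$ for all $a \in A$. To compare the two
products, we need the following lemma:

\begin{Lemma} \label{Kappa}
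For bimodules~$M$ and~$N$, the map
\[\kappa \colon M_{\ad} \ot N_{\ad} \to (M \ot N)_{\ad},~
m \ot n \mapsto (m \ra R_2) \ot S(R_1).n\]
is $A$-linear. For $x \in HH^p(A,M_{\ad})$ and $y \in HH^q(A,N_{\ad})$, we have
\[\Omega(x) \odot \Omega(y) = \Omega(\kappa_*(x \odot y)).\]
\end{Lemma}
\begin{proof}
The action on $(M \ot N)_{\ad}$ is given by
$(m \ot n) \ra a = (m \ra a_{(2)}) \ot S(a_{(1)}).n.a_{(3)}$. Therefore
\begin{align*}
\kappa((m \ra a_{(1)}) \ot (n \ra a_{(2)}))
&= (m \ra a_{(1)}R_2) \ot S(a_{(2)}R_1).n.a_{(3)} \\
&= (m \ra R_2 a_{(2)}) \ot S(R_1 a_{(1)}).n.a_{(3)} = \kappa(m \ot n) \ra a.
\end{align*}
For $p=q=0$, the second assertion holds because $\kappa(m \ot n) = m \ot n$
if~$m$ is invariant. If $p>0$, we choose an exact sequence
$0 \to M \to I \to M' \to 0$ with an injective bimodule~$I$. Then~$\Omega(x)$,
and hence~$x$, lies in the image of the connecting homomorphism. By the Leibniz
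rule and the naturality of~$\Omega$ and~$\kappa$, both sides of our equation
commute with this homomorphism, so the assertion for~$(p,q)$ follows from the
one for~$(p-1,q)$. The same argument lowers~$q$, with the same sign~$(-1)^p$ on
both sides.
\end{proof}

\begin{Proposition} \label{Verlinde}
We have $\gS(x*y) = \gS(x)\gS(y)$ for all $x,y \in V$.
\end{Proposition}
\begin{proof}
By Lemma~\ref{Kappa} and Equation~\eqref{Cup}, it suffices to prove that
$\sigma \circ \mu' \circ \kappa = \mu \circ (\sigma \ot \sigma)$. As~$S$ is
antimultiplicative, this means that
\[\bar{\Phi}\big((\varphi \ra R_2)(S(R_1).\psi)\big) = \bar{\Phi}(\psi)\bar{\Phi}(\varphi)\]
for $\varphi,\psi \in D$. We denote further copies of the R-matrix by primes.
By~\eqref{DeltaQ}, we have
$\bar{\Phi}(\varphi\psi) = \psi(R_2R'_1)\, R_1 \bar{\Phi}(\varphi) R'_2$. If we
combine this with~\eqref{PhiLin} and
$(\id \ot \Delta)(R) = R''_1R'''_1 \ot R'''_2 \ot R''_2$, the left-hand side
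becomes
\[\psi\big(R_2 R'_1 S^{-1}(R'''_1) S^{-1}(R''_1)\big) \;
R_1 S^{-1}(R''_2) \, \bar{\Phi}(\varphi) \, R'''_2 R'_2.\]
Here $R'_1 S^{-1}(R'''_1) \ot R'''_2R'_2 = (S^{-1} \ot \id)(RR^{-1}) = 1 \ot 1$.
Since $(S \ot S)(R)=R$, what remains is
$\psi(R_2R''_1)\,R_1R''_2\,\bar{\Phi}(\varphi) = \bar{\Phi}(\psi)\bar{\Phi}(\varphi)$.
\end{proof}

In particular, $*$~is graded-commutative and $\gS(\Lambda)=1$. We do not claim
this proposition as new: In degree zero, it is Drinfel'd's theorem that
$\bar{\Phi}$ is multiplicative on class functions (see~\cite[Par.~3.2]{SZ}), and
in general it is a form of the Verlinde formula for Hochschild cochains of
Schweigert and Woike~\cite{SW}. We have included a proof in order to have it
for precisely the map~$\gS$ of~\cite{LMSS}.

\section{The Logarithm of the Ribbon Element} \label{Sec:Log}
We first recall the notion of a differential operator on a graded-commutative
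algebra (see~\cite{Ko}). We write~$L_x$ for left multiplication by~$x$, and all
commutators of operators are graded commutators. A homogeneous linear
operator~$P$ has order zero if it is of the form~$L_x$. It has order at most~$r$
if $[P,L_x]$ has order at most~$r-1$ for all homogeneous~$x$.

\begin{Lemma} \label{Diff}~
\begin{enumerate}
\item
The commutator of two operators of order at most one has order at most one.
\item
An operator of order at most two commutes with~$L_e$ for every idempotent~$e$
of degree zero.
\item
An operator~$P$ of degree zero with $P(1)=0$ has order at most two if
\begin{align*}
P(xyz) = {}& P(xy)z + xP(yz) + (-1)^{|y||z|} P(xz)y \\
& - P(x)yz - xP(y)z - xyP(z)
\end{align*}
for all homogeneous elements $x,y,z$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The first assertion follows from the Jacobi identity. The second one holds
because $[[[P,L_e],L_e],L_e] = [P,L_e]$. The equation in the third one states
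that $P' := [[P,L_x],L_y]$ satisfies $P'(z) = P'(1)z$.
\end{proof}

On~$V$, there are two notions of order. We speak of the cup order and the
convolution order, and reserve the notation~$L_x$ for the cup product. By
Proposition~\ref{Verlinde}, an operator~$P$ has convolution order at most~$r$
if and only if $\gS P \gS^{-1}$ has cup order at most~$r$.

\begin{Definition}
We set $\ell := \log(v_u) \in Z(A)$ and define the operators
\[E := L_\ell, \qquad F := -\gS E \gS^{-1}, \qquad H := [E,F]\]
on~$V$. They do not depend on the choice of~$\rho$.
\end{Definition}

Everything that follows rests on the next result:

\begin{Proposition} \label{OrderTwo}
The operator~$E$ has convolution order at most two. Equivalently, $F$~has cup
order at most two.
\end{Proposition}
\begin{proof}
Let $\theta := (\Delta \ot \id) \circ \Delta$, and let~$C$ be the centralizer
of~$\theta(A)$ in~$A^{\ot 3}$. If~$\tau$ interchanges the last two tensor
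factors, the automorphism $\alpha(c) := R_{23}^{-1}\tau(c)R_{23}$
of~$A^{\ot 3}$ satisfies $\alpha \circ \theta = \theta$, and therefore
preserves~$C$. For $a \in Z(A)$, we set
\begin{gather*}
a_{[1]} := a \ot 1 \ot 1, \qquad a_{[2]} := 1 \ot a \ot 1, \qquad
a_{[3]} := 1 \ot 1 \ot a, \qquad a_{[123]} := \theta(a), \\
a_{[12]} := \Delta(a) \ot 1, \qquad a_{[23]} := 1 \ot \Delta(a), \qquad
a_{[13]} := \alpha(a_{[12]}).
\end{gather*}
This defines seven algebra homomorphisms from~$Z(A)$ to~$C$. From
$\Delta(v) = Q(v \ot v)$, we get
\begin{gather*}
v_{[23]} = Q_{23} \, v_{[2]} v_{[3]}, \qquad
v_{[13]} = R_{23}^{-1} Q_{13} R_{23} \, v_{[1]} v_{[3]}, \\
v_{[123]} = (\Delta \ot \id)(Q) \, v_{[12]} v_{[3]}.
\end{gather*}
Equation~\eqref{DeltaQ} now yields the lantern relation
\[v_{[123]} \, v_{[1]} v_{[2]} v_{[3]} = v_{[23]} \, v_{[13]} \, v_{[12]}.\]
By Proposition~\ref{Log}, the element
\[\ell_{[123]} + \ell_{[1]} + \ell_{[2]} + \ell_{[3]}
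- \ell_{[12]} - \ell_{[23]} - \ell_{[13]}\]
lies in~$[C,C]$. By Proposition~\ref{Trace}, the corresponding combination of
the maps~$\theta_c^*$ therefore vanishes.

We evaluate these maps on $x \times y \times z$ for homogeneous elements
$x,y,z$ of $V = HH^*(A,A^*)$. In this description of~$V$, the operator~$E$ is
the transpose of the map that multiplies the entry~$a_0$ of a Hochschild chain
by~$\ell$. On the chains of a tensor product of algebras, multiplication of this
entry by~$\ell$ in one tensor factor commutes with the Alexander-Whitney map.
For $c=\ell_{[12]}$, the chain map~$\theta_c$ is obtained by first
applying~$\Delta$, then multiplying by $\ell \ot 1$, and then applying
$\Delta \ot \id$. So it follows from~\eqref{ConvCross} that
$\theta_c^*(x \times y \times z) = E(x*y)*z$. In the same way, the elements
$\ell_{[23]}$, $\ell_{[123]}$, $\ell_{[1]}$, $\ell_{[2]}$ and~$\ell_{[3]}$ give
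\[x*E(y*z), \quad E(x*y*z), \quad E(x)*y*z, \quad x*E(y)*z, \quad x*y*E(z).\]
Finally, we have $\theta_{\alpha(c)}^* = \theta_c^* \circ \alpha^*$, and
$\alpha^* = \tau^*$ because~$\alpha$ and~$\tau$ differ by an inner
automorphism. Hence~$\ell_{[13]}$ gives $(-1)^{|y||z|} E(x*z)*y$. We have thus
established the identity in Lemma~\ref{Diff}.3 for~$E$ and the convolution
product. Since~$\ell$ is nilpotent, we also have
$E(\Lambda) = \varepsilon(\ell)\Lambda = 0$.
\end{proof}

We note that Vafa's argument applies determinants to the same relation, and
therefore sees only the semisimple part of~$v$ (see \cite{E}, \cite{V}).
Proposition~\ref{Log} supplies the complementary information about its
unipotent part.

We set $\gU := \gS\T\gS^{-1}$. On each of the finite-dimensional spaces~$V^n$,
we have the Jordan decompositions
\[\T = \T_s \exp(E), \qquad \gU = \gU_s \exp(-F),\]
where $\T_s = L_{v_s}$ and $\gU_s = \gS\T_s\gS^{-1}$. Equation~\eqref{STS} can
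be written as $(\T\gS)^3 = \rho(v)\gS^2$. It follows that~$\gS^2$ commutes
with~$\T\gS$, and hence with~$\T$, $\T_s$ and~$E$. From this and
Proposition~\ref{Verlinde}, we get
\begin{equation} \label{FConv}
F(x) = -\gS^{-1}(\ell) * x, \qquad \gU_s(x) = \gS^{-1}(v_s) * x.
\end{equation}
It also follows that $\T\gU\T = (\T\gS)^3\gS^{-3} = \rho(v)\gS^{-1}$.
Conjugating this equation by~$\gS$, we arrive at
\begin{equation} \label{Braid}
\T\gU\T = \rho(v)\,\gS^{-1} = \gU\T\gU.
\end{equation}

\begin{Proposition} \label{Triple}
We have $[H,E]=2E$ and $[H,F]=-2F$. The operators~$E$, $F$ and~$H$ commute
with~$\T_s$, with~$\gU_s$, and with~$L_e$ for every central idempotent~$e$.
Both the cup order and the convolution order of~$H$ are at most one.
\end{Proposition}
\begin{proof}
The element~$v_s$ is a linear combination of central idempotents, and
so~$\gS^{-1}(v_s)$ is a linear combination of idempotents for~$*$. For each of
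the two products, one of the operators~$E$ and~$F$ has order zero and the other
has order at most two. This proves the last assertion and, by
Lemma~\ref{Diff}.2, the second one. It also shows that~$[E,H]$ has cup order
zero and that~$[F,H]$ has convolution order zero. In particular,
$[E,[E,H]] = 0 = [F,[F,H]]$, so that
\begin{align*}
\T F \T^{-1} &= \exp(E) F \exp(-E) = F + H + \tfrac{1}{2}[E,H], \\
\gU^{-1} E\, \gU &= \exp(F) E \exp(-F) = E - H - \tfrac{1}{2}[F,H].
\end{align*}
By~\eqref{Braid}, we have $\gU^{-1}\T\gU = \T\gU\T^{-1}$. Taking logarithms of
the unipotent parts gives $\gU^{-1}E\,\gU = -\T F\T^{-1}$, and therefore
\[2E + [E,H] = -2F + [F,H].\]
The left-hand side has the form~$L_z$ with $z \in Z(A)$, and so it
maps~$\Lambda$ to~$\varepsilon(z)\Lambda$. The right-hand side has convolution
order zero, and so it is determined by its value on~$\Lambda$. Both sides are
therefore equal to~$\varepsilon(z)\id_V$. As~$E$ is nilpotent and~$[E,H]$ is a
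commutator, the trace of the left-hand side on~$V^0$ vanishes. Hence
$\varepsilon(z)=0$, which proves the two relations.
\end{proof}

Every~$V^n$ is thus a finite-dimensional $\sltwo$-module. We will write
\[W := \exp(E)\exp(-F)\exp(E)\]
for the usual Weyl group element. It interchanges the eigenspaces of~$H$ for
the eigenvalues~$k$ and~$-k$, and it maps a lowest weight vector~$x$ with
eigenvalue~$-k$ to a nonzero multiple of~$E^k(x)$.

\section{Characters and the Higman Ideal} \label{Sec:Char}
In this section, we only work in degree zero. Let~$J$ be the radical of~$A$.
The Reynolds ideal
\[\Rey(A) := \{z \in Z(A) \mid zJ = 0\}\]
corresponds to the trace forms that vanish on~$J$, i.e., to the span of the
characters of the $A$-modules. It is therefore not only an ideal of~$Z(A)$, but
also a subalgebra for the convolution product that contains~$\Lambda$.

If $(b_i)$ and~$(b^i)$ are dual bases of~$A$ with respect to~$\lambda$, the
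Higman ideal of~$Z(A)$ is
\[\Hig(A) := \Big\{\sum_i b_i y b^i \;\Big|\; y \in A\Big\}.\]
The trace form that corresponds to $\sum_i b_iyb^i$ takes~$a$ to the trace of
the map $x \mapsto axy$ on~$A$. This form depends on~$y$ only modulo $J+[A,A]$,
and for an idempotent~$y$ it is the character of~$Ay$. So $\Hig(A)$ corresponds
to the span of the characters of the projective modules, and in particular
$\Hig(A) \subset \Rey(A)$. If~$B$ is a block of~$A$ with unit element~$1_B$,
the dimension of $1_B\Hig(A)$ is the rank of the Cartan matrix of~$B$, which is
not zero.

It is known that
\begin{equation} \label{SHig}
\gS(\Hig(A)) = \Hig(A)
\end{equation}
(see \cite{CW}, \cite{GR}, \cite{LQ2}). To recall the reason, we consider
$A \ot A$ for a moment with the bimodule structure $a.(x \ot y).b = ax \ot yb$.
Its invariants are the tensors $\sum_i b_iy \ot b^i$. As its adjoint module is
free, they are also the elements of $(A \ot A) \ra \Lambda$. Applying the
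multiplication map gives $\Hig(A) = A \ra \Lambda$, and this space is preserved
by every automorphism of~$A_{\ad}$.

\begin{Lemma} \label{Idem}
Every element of~$Z(A)$ that is idempotent for the convolution product lies
in~$\Rey(A)$.
\end{Lemma}
\begin{proof}
Let $I \subset Z(A)$ correspond to the trace forms that vanish on all
idempotents of~$A$. The characters of the simple modules are dual to the
conjugacy classes of primitive idempotents, so we have
$Z(A) = \Rey(A) \oplus I$. If $e \in A$ is an idempotent, then~$\Delta(e)$ is an
idempotent of~$A \ot A$. As~$K$ is algebraically closed, $\Delta(e)$ is
therefore a sum of conjugates of elements $e' \ot e''$ with primitive
idempotents $e',e'' \in A$. This shows that~$I$ is an ideal for the convolution
product.

Suppose that~$I$ is not nilpotent for this product. Then it contains an
element~$p \neq 0$ with $p*p=p$. By~\eqref{SHig} and
Proposition~\ref{Verlinde}, $\Hig(A)$ is also an ideal for the convolution
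product, so that
\[p * \Hig(A) \subset I \cap \Rey(A) = 0.\]
Applying~$\gS$, we find that the nonzero central idempotent~$\gS(p)$
annihilates~$\Hig(A)$. This contradicts the fact that $1_B\Hig(A) \neq 0$ for
every block~$B$.

So~$I$ is nilpotent. The component in~$\Rey(A)$ of an idempotent for~$*$ is
again such an idempotent, and two commuting idempotents with nilpotent
difference are equal.
\end{proof}

\begin{Proposition} \label{WRey}
For every block~$B$, we have $W(1_B) \in \Rey(A)$.
\end{Proposition}
\begin{proof}
The bijection~$\T_s$ preserves the ideal~$\Rey(A)$. By~\eqref{FConv} and
Lemma~\ref{Idem}, $\gU_s$ is the convolution with an element of~$\Rey(A)$, and
therefore also preserves it. Equation~\eqref{Braid} and
Proposition~\ref{Triple} give $\T_s\gU_s\T_s W = \rho(v)\gS^{-1}$. Since
$\gS^{-1}(1)=\Lambda$, we obtain
\[W(1) = \rho(v)\,(\T_s\gU_s\T_s)^{-1}(\Lambda) \in \Rey(A).\]
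Again by Proposition~\ref{Triple}, we have $W(1_B) = 1_BW(1)$.
\end{proof}

\section{The Hodge Decomposition} \label{Sec:Hodge}
The eigenspaces of~$H$ do not form a grading of the ring~$V$, because~$H(1)$ is
in general not zero. But since~$H$ has cup order at most one, there is a linear
map $\delta \colon V \to V$ such that
\begin{equation} \label{delta}
[H,L_x] = L_{\delta(x)}.
\end{equation}
It is given by $\delta(x) = H(x) - xH(1)$, and~\eqref{delta} shows that it is a
derivation for the cup product.

\begin{Definition}
We set $HH^n_{(j)}(A) := \{x \in HH^n(A,A) \mid \delta(x) = jx\}$ and say that
its elements have weight~$j$. For a block~$B$, we set
$HH^n_{(j)}(B) := 1_B \, HH^n_{(j)}(A)$, which is a subspace of
$1_BV^n = HH^n(B,B)$, and
\[m_B := \max\{m \ge 0 \mid \ell^m 1_B \neq 0\}.\]
\end{Definition}

The unit map $K \to A_{\ad}$ and~$\Omega$ induce a homomorphism from the
cohomology ring $\Ext_A^*(K,K)$ to~$V$. On the other hand, the projection
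$A \to A/J$ induces the evaluation map
\[\chi \colon HH^n(A,A) \to HH^n(A,A/J) \cong \bigoplus_X \Ext^n_A(X,X),\]
where~$X$ runs through the isomorphism classes of simple modules. We denote the
Gerstenhaber bracket of~$x$ and~$y$ by~$\{x,y\}$.

\begin{Theorem} \label{Main}
Let~$A$ be a factorizable ribbon Hopf algebra over an algebraically closed
field of characteristic zero.
\begin{enumerate}
\item
We have $HH^n(A,A) = \bigoplus_{j=0}^\infty HH^n_{(j)}(A)$ for all~$n$. The
central idempotents and the classes coming from $\Ext^*_A(K,K)$ have weight
zero, and~$\ell$ has weight two.
\item
If~$x$ has weight~$j$ and~$y$ has weight~$k$, then~$xy$ has weight~$j+k$
and~$\{x,y\}$ has weight~$j+k-1$.
\item
Let~$B$ be a block and $m:=m_B$. Then $HH^n_{(j)}(B)=0$ for $j>2m$, and for all
$n$ and $0 \le j \le m$, the map
\[HH^n_{(j)}(B) \to HH^n_{(2m-j)}(B),~x \mapsto \ell^{m-j}x\]
is bijective.
\item
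The evaluation map~$\chi$ is injective on~$HH^n_{(0)}(A)$.
\end{enumerate}
\end{Theorem}
\begin{proof}
(1) The map that takes~$x$ to the restriction of~$L_x$ embeds~$V^n$ into the
finite-dimensional $\sltwo$-module $\Hom_K(V^0,V^n)$. Its image is annihilated
by~$E$, because $[E,L_x]=0$, and by~\eqref{delta} it carries~$\delta$ into the
action of~$H$. On the kernel of~$E$ in a finite-dimensional $\sltwo$-module,
$H$~is diagonalizable with nonnegative integer eigenvalues. This proves the
decomposition.

By Proposition~\ref{Triple}, central idempotents have weight zero and~$\ell$
has weight two. Let $r \in \Ext_A^*(K,K)$, and let~$\bar{r}$ be its image in~$V$.
By~\eqref{Cup}, we have $\Omega(x)\bar{r} = \Omega(x \odot r)$ for
$x \in HH^*(A,A_{\ad})$. Since~$\odot$ is natural, right multiplication
by~$\bar{r}$ commutes with~$\gS$. It also commutes with~$E$, and hence
with~$H$. So $H(\bar{r}) = H(1)\bar{r}$, which means that $\delta(\bar{r})=0$.

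(2) The assertion about~$xy$ holds because~$\delta$ is a derivation. For the
bracket, let $\gB \colon V^n \to V^{n-1}$ be the transpose of Connes' operator
on the Hochschild homology of~$A$, where we again use $V=HH^*(A,A^*)$. We need
two known facts. First, Tradler's theorem~\cite{T} states that, for an algebra
with a nondegenerate trace form, $\gB$~is a Batalin-Vilkovisky operator for the
cup product that generates the Gerstenhaber bracket. This means that
\begin{equation} \label{BV}
[[\gB,L_x],L_y] = \pm L_{\{x,y\}},
\end{equation}
with a sign that depends only on the degrees. Second, Connes' operator is
natural for algebra homomorphisms, and on homology it satisfies the Leibniz rule
with respect to the K\"unneth isomorphism (see~\cite[Sec.~4.3]{L}).
By~\eqref{ConvCross}, $\gB$~is therefore a graded derivation for the
convolution product.

Since~$\gB$ vanishes on~$V^0$, the second fact and~\eqref{FConv} show
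that~$\gB$ commutes with~$F$ and~$\gU_s$. By the first fact, $\gB$~has cup order
at most two, so it commutes with~$\T_s$ by Lemma~\ref{Diff}.2. Moreover, we have
$[E,[E,\gB]]=0$, because $\{\ell,\ell\}$ has degree~$-1$. In a
finite-dimensional $\sltwo$-module, a vector that is annihilated by~$F$
and~$E^2$ is the sum of an invariant vector and an eigenvector of~$H$ with
eigenvalue~$-1$. If we apply this to the modules $\Hom_K(V^n,V^{n-1})$, we get a
decomposition
\[\gB = \gB_0 + \gB_1, \qquad \gB_0 = \gB + [H,\gB], \qquad [H,\gB_1] = -\gB_1,\]
in which~$\gB_0$ commutes with~$E$ and~$F$. The formula for~$\gB_0$ shows that
it also commutes with~$\T_s$ and~$\gU_s$. It therefore commutes with~$\T$
and~$\gU$, and so with~$\gS$ by~\eqref{Braid}.

Both~$\gB$ and~$H$ have convolution order at most one. By Lemma~\ref{Diff}.1,
the same holds for~$\gB_0$. Hence $\gB_0 = \gS\gB_0\gS^{-1}$ has cup order at
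most one, and we can replace~$\gB$ by~$\gB_1$ in~\eqref{BV}. Taking the
commutator of that equation with~$H$ gives
\[[H,L_{\{x,y\}}] = (-1+j+k)\,L_{\{x,y\}},\]
as asserted.

(3) By Proposition~\ref{Triple}, every $HH^n(B,B)$ is an $\sltwo$-submodule
of~$V^n$. In characteristic zero, a derivation of a finite-dimensional algebra
preserves the radical. The radical of the local algebra~$Z(B)$ is therefore
stable under~$\delta$, and consequently under~$H$. As~$H$ is diagonalizable, it
has an eigenvector $w \in Z(B)$ outside this radical, and~$w$ is invertible
in~$Z(B)$. If~$k$ is its eigenvalue, Equation~\eqref{delta} gives
\[H(xw) = (\delta(x) + kx)\,w.\]
So multiplication by~$w$, which commutes with~$E$, maps $HH^n_{(j)}(B)$
bijectively onto the eigenspace of~$H$ in $HH^n(B,B)$ for the eigenvalue~$j+k$.

All weights are nonnegative and~$1_B$ has weight zero, so~$k$ is the smallest
eigenvalue of~$H$ on~$Z(B)$. Therefore~$E^{-k}$ is the highest power of~$E$ that
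does not vanish on~$Z(B)$, which means that $k=-m$. The assertion now follows
from the fact that, in a finite-dimensional $\sltwo$-module, $E^i$~maps the
eigenspace for~$-i$ bijectively onto the eigenspace for~$i$, for every
$i \ge 0$.

(4) The kernel of~$\chi$ is stable under the central idempotents. So it
suffices to consider $x \in HH^n_{(0)}(B)$ with $\chi(x)=0$, where~$B$ is a
block. Multiplication by an element of~$\Rey(A)$ is a bimodule endomorphism
of~$A$ that factors through~$A/J$. Proposition~\ref{WRey} therefore yields
$x\,W(1_B)=0$. Since~$x$ has weight zero, $L_x$~commutes with~$H$, and so~$x$
annihilates every component of~$W(1_B)$ in the eigenspace decomposition of~$H$.

By the proof of~(3), the eigenvalues of~$H$ on~$Z(B)$ lie between~$-m$ and~$m$,
where $m=m_B$. If~$z$ is the component of~$1_B$ for the eigenvalue~$-m$, we
therefore have $E^m(z) = E^m(1_B) = \ell^m 1_B$. The component of~$W(1_B)$ for
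the eigenvalue~$m$ is~$W(z)$, which is a nonzero multiple of this element. So
$\ell^m x = 0$, and~(3) implies that $x=0$.
\end{proof}

Already in low degrees, the theorem restricts the algebras that can occur as
blocks of factorizable ribbon Hopf algebras:

\begin{Cor} \label{Center}
Let~$B$ be a block of~$A$, and set $m:=m_B$ and $Z_j := HH^0_{(j)}(B)$.
\begin{enumerate}
\item
The center $Z(B) = Z_0 \oplus \dots \oplus Z_{2m}$ is a graded algebra with
$Z_0 = K1_B$ and $Z_{2m} = K\ell^m1_B$. We have $\dim Z_j = \dim Z_{2m-j}$, and
$\dim Z_j \le \dim Z_{j+2}$ for $j<m$. The Loewy length of~$Z(B)$ lies
between~$m+1$ and~$2m+1$.
\item
We have $1_B\Hig(A) \subset Z_m$.
\item
The Lie algebra $HH^1(B,B)$ is graded by the weight minus one, and this grading
is nonnegative.
\item
If~$B_0$ is the block of the trivial module, we have $m_B \le m_{B_0}$.
\end{enumerate}
\end{Cor}
\begin{proof}
Nilpotent central elements lie in the kernel of~$\chi$, and~$Z(B)$ is local. So
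Theorem~\ref{Main}.4 gives $Z_0=K1_B$, and the rest of the first assertion
follows from Theorem~\ref{Main}.3.

Since $\ell \in J$, the operator~$E$ vanishes on~$\Hig(A)$. By~\eqref{SHig}, so
do~$F$ and~$H$. With~$w$ as in the proof of Theorem~\ref{Main}.3, it follows
that $zw^{-1} \in Z_m$ for $z \in 1_B\Hig(A)$. As~$z$ is annihilated by the
radical of~$Z(B)$, it is a scalar multiple of~$zw^{-1}$. This proves the second
assertion.

A derivation of~$A$ preserves~$J$ and induces an inner derivation of~$A/J$.
So~$\chi$ vanishes on $HH^1(A,A)$, and $HH^1_{(0)}(A)=0$. Together with
Theorem~\ref{Main}.2, this proves the third assertion.

Finally, set $k := m_{B_0}+1$. Then~$F^k$ vanishes on~$Z(B_0)$, which
contains~$\Lambda$. As~$F^k$ has convolution order zero, we get $F^k=0$, and
therefore $E^k=0$.
\end{proof}

\begin{Cor} \label{Cartan}
Let~$B$ be a block that is not semisimple, and let~$r$ be the rank of its Cartan
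matrix. Then~$r$ is smaller than the number of simple $B$-modules, and we have
$m_B \ge 1$ and
\[\dim Z(B) \ge m_B + 1 + r.\]
\end{Cor}
\begin{proof}
As~$B$ is not semisimple, we have $1_B \notin \Rey(A)$. By
Proposition~\ref{WRey}, the element~$W(1_B)$ is therefore different from~$1_B$,
and so it is not invariant under~$\sltwo$. This implies that $m_B \ge 1$. We
have just seen that $\Hig(A)$ consists of invariant elements. So~$W(1_B)$ lies
in $1_B\Rey(A)$, but not in $1_B\Hig(A)$, and the dimensions of these two spaces
are the number of simple $B$-modules and~$r$. Finally, $Z(B)$ contains a
nontrivial simple $\sltwo$-module of dimension~$m_B+1$, which intersects the
Higman ideal trivially.
\end{proof}

That the Cartan matrix of the whole algebra is singular if~$A$ is not semisimple
is a special case of a theorem of Etingof and Ostrik~\cite{EO}.

\begin{Example}
Let~$A$ be the small quantum group of~$\sltwo$ at a root of unity of odd order.
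Each of its nonsemisimple blocks~$B$ has a three-dimensional center
(see~\cite{Ke}), so Corollary~\ref{Cartan} forces $m_B=r=1$. The components
of~$Z(B)$ of weight zero, one and two are~$K1_B$, $1_B\Hig(A)$
and~$K\ell 1_B$. In every degree, the parts of weight zero and weight two are
isomorphic, and so~$HH^1(B,B)$ is concentrated in weight one.
\end{Example}

For the principal blocks of general small quantum groups, we expect that the
weight corresponds to the degree of polyvector fields under a suitable form of
the isomorphism in~\cite{BL}. We have not proved this comparison.

\end{document}
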